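\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cost}{\mathcal C}
\newcommand{\Leb}{\mathcal L^d}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\title[An exponential speed limit for mixing]{An exponential speed limit for universal mixing by flows of bounded variation or deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

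\begin{document}

\begin{abstract}
Bressan's mixing conjecture has recently been disproved: an incompressible flow can mix one given set superexponentially fast in the $L^1$ norm of its velocity gradient. We prove that the exponential bound does hold at this endpoint for flows that have to mix many sets. The $H^s\to H^{-s}$ norm of the solution operator of the transport equation is bounded below by a negative exponential of the cost, and so is the mixing norm of most sublevel sets of a given function. The rate is optimal, and only the symmetric gradient enters the cost. These bounds follow from an estimate for the entropy produced by the flow at any fixed resolution. For divergence-free $BV$ fields, a convolution kernel adapted to the singular part of the gradient shows that at small scales the entropy is governed by the differential of the flow. As consequences, we extend Ruelle's inequality to time-periodic $BV$ flows and we obtain a logarithmic lower bound for the mixing time of the associated diffusions.
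\end{abstract}

\maketitle

\section{Introduction}

We study a scalar $\theta$ carried by a velocity field $b$ on the torus $\T^d=\R^d/\Z^d$, $d\ge2$, according to
\begin{equation}\label{T}\tag{T}
\partial_t\theta+\dv(b\,\theta)=\kappa\Delta\theta\qquad\text{in }\T^d\times(0,T).
\end{equation}
The main case is $\kappa=0$ and $\dv b=0$. We ask how fast $b$ can mix when its gradient $Db$, or only its symmetric gradient $Eb=\frac12(Db+Db^T)$, is controlled as a measure. Functions and measures on $\T^d$ are identified with their periodic extensions. The letters $c,C$ denote positive constants depending only on $d$, unless a subscript says otherwise.

\subsection{A brief background}
Bressan \cite{Br} conjectured that a nearly incompressible flow which mixes one half of the torus with the other down to scale $\delta$ must satisfy
\begin{equation}\label{eq:bressan}
\int_0^T|Db_t|(\T^d)\dd t\gtrsim\log\frac1\delta .
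\end{equation}
Crippa and De Lellis \cite{CDL} proved this with the $L^p$ norm of $Db_t$ on the left, for any $p>1$. The corresponding bound for negative Sobolev norms of $\theta$ is due to Seis \cite{Se13} and to Iyer, Kiselev and Xu \cite{IKX}. Inequality \eqref{eq:bressan} also holds with a Hardy norm \cite{HSSS}, and for shear flows \cite{Co}. For $p>1$ the exponential rate cannot be improved, even for \emph{universal} mixers, which mix all initial data at once. Indeed, Elgindi, Liss and Mattingly \cite{ELM} exhibit a time-periodic Lipschitz field on $\T^2$ such that
\begin{equation}\label{eq:ELM}
\|\theta_t\|_{H^{-1}}\le Ce^{-ct}\|\theta_0\|_{H^1}\qquad\text{for every $\theta_0$ with zero mean.}
\end{equation}

The endpoint $p=1$ is different. Bou-Rabee and Cooperman \cite{BC} have disproved \eqref{eq:bressan}. At cost $CM$, their flows mix the half torus to scale $\delta=e^{-M\log M}$ with accuracy $\delta$, so that the $H^{-1}$ norm is $O(\delta)$ as well. In the opposite direction, the bound available in the literature for general $BV$ fields is the tower of exponentials of Huysmans and Said \cite{HS}. This leaves open whether a $BV$ field can improve on \eqref{eq:ELM}, that is, whether \emph{superexponential universal mixers} exist.

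A related question concerns time-periodic fields. For $b\in L^1_tW^{1,p}_x$ with $p>1$, Bru\`e, Colombo and Johansson \cite{BCJ} defined Lyapunov exponents, extended the entropy inequality of Ruelle \cite{Ru}, and derived an asymptotic form of \eqref{eq:bressan}. See also \cite{Pe} for Pesin's formula in non-smooth settings. The Sobolev theory rests on the estimate of \cite{CDL} for the logarithm of the distance between two trajectories. The analogous estimate with the $L^1$ norm would imply \eqref{eq:bressan}, so it is false. We are not aware of any bound on the entropy of a general $BV$ flow.

We answer both questions with an idea taken from the study of energy conservation. For the inhomogeneous Euler equations, Inversi and Violini \cite{IV} bound the flux through a single small scale in two steps. A radial kernel sees only $Eb$, and gives a bound for $BD$ velocities. For $BV$ velocities the kernel can be optimized, and incompressibility then removes the contribution of the singular part of $Db$. The optimization is due to Ambrosio \cite{Am} and Alberti, and was brought to the Euler equations by De Rosa and Inversi \cite{DRI}. We apply the same two steps to the flux of \emph{information}. The flows of \cite{BC} gain by using the same shear at many scales. This does not affect an estimate that involves one scale only.

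\subsection{Main results}
The following notion covers deterministic and diffusive flows, and requires no uniqueness theory.

\begin{definition}\label{d:process}
Let $b\in L^1((0,T);BD(\T^d))$, $\kappa\ge0$ and $L\ge1$. A Lagrangian process for $b$ is a continuous adapted process $X$ in $\R^d$ such that $X_0$ is uniform in $[0,1)^d$,
\[
X_t=X_0+\int_0^tb(s,X_s)\dd s+\sqrt{2\kappa}\,B_t
\]
for a Brownian motion $B$, and the law of $X_t$ on $\T^d$ is at most $L\Leb$ for every $t$. Its cost is
\[
\cost:=1+\log L+L\int_0^T|Eb_t|(\T^d)\dd t .
\]
Its solution operator $P_T$ is defined on $L^2(\T^d)$ by $\int\varphi\,P_T\theta=\E[\theta(X_0)\varphi(X_T)]$.
\end{definition}

The smooth nearly incompressible flows of \cite{Br} and the regular Lagrangian flows of \cite{Am} are examples, once the initial point is chosen at random. For an incompressible flow, $L=1$ and $P_T\theta=\theta\circ X_T^{-1}$. For $s>0$ we set
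\[
\|P_T\|_s:=\sup\Big\{\|P_T\theta\|_{H^{-s}}\ :\ \|\theta\|_{H^s}\le1,\ \int\theta=0\Big\}.
\]

\begin{theorem}\label{t:mixing}
Let $X$ be a Lagrangian process for $b\in L^1_tBD_x$, with $\kappa=0$.
\begin{enumerate}
\item[(i)] For every $s>0$,
\[
\|P_T\|_s\ge c_s\exp\big(-C(1+s)\,\cost\big).
\]
\item[(ii)] Let $m\ge4$, $\alpha>0$ and $A_k=\{k-1\le mx_d<k\}$ for $k=1,\dots,m$. If $\fint_BP_T\one_{A_k}\ge\alpha/m$ for every $k$ and every ball $B$ of radius $1/m$, then
\[
\cost\ge c\,\frac\alpha L\log m .
\]
\item[(iii)] Let $f:\T^d\to[0,1]$ be uniformly distributed, with $\|f(\cdot+h)-f\|_{L^1}\le A|h|^\beta$ for all $h$ and some $A>0$, $\beta\in(0,1]$. Then for every $\delta\in(0,1)$,
\[
\mathcal L^1\Big(\Big\{y\in[0,1]\ :\ \big\|P_T\big(\one_{\{f<y\}}-y\big)\big\|_{H^{-1}}\le\delta\Big\}\Big)\le\frac{C_{A,\beta}\,\cost}{\log(1/\delta)} .
\]
\end{enumerate}
\end{theorem}

By (i), there are no superexponential universal mixers with $\sup_t|Eb_t|(\T^d)<\infty$. Together with \eqref{eq:ELM}, this shows that on $\T^2$ the least value of $\int|Db_t|$, or of $\int|Eb_t|$, among incompressible flows with $\|P_T\|_1\le\delta$ is of order exactly $\log(1/\delta)$ as $\delta\to0$. Part (ii) is Bressan's inequality \eqref{eq:bressan}, with $1/\delta$ colours in place of two. Part (iii) applies to the strips $\{0\le x_d<y\}$. For each flow, the exponential bound holds for all widths $y$ outside a set of small measure. The flows of \cite{BC} show that an exceptional set must be allowed, since for them it contains $y=1/2$.

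Theorem~\ref{t:mixing} is a consequence of an entropy estimate. For an integer $n\ge2$, divide $\T^d$ into $n^d$ cubes of side $1/n$ and let $[x]_n$ be the cube containing $x$. We write $H(\cdot\,|\,\cdot)$ for conditional entropy. For a matrix $W$ with singular values $\sigma_i$ we put $J(W):=\prod_i\max\{1,\sigma_i\}$.

\begin{theorem}\label{t:entropy}
Let $X$ be a Lagrangian process for $b$, and let $H_n(T):=H\big([X_T]_n\,\big|\,[X_0]_n\big)$.
\begin{enumerate}
\item[(i)] If $b\in L^1_tBD_x$, then for every $n\geq 2$,
\begin{equation}\label{eq:entropy}
H_n(T)+H\big([X_0]_n\,\big|\,[X_T]_n\big)\le C\big(\cost+\kappa Tn^2\big).
\end{equation}
\item[(ii)] Let $b\in L^1_tBV_x$ be divergence-free, let $X$ be its regular Lagrangian flow, and let $W_T$ be the differential in measure of $X_T$. Then $\log J(W_T)$ is integrable and
\begin{equation}\label{eq:limit}
\limsup_{n\to\infty}\Big|H_n(T)-\int_{\T^d}\log J(W_T)\dd x\Big|\le C .
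\end{equation}
\end{enumerate}
\end{theorem}

The differential in measure is recalled in Section~\ref{ss:flows}. The point of \eqref{eq:limit} is that $C$ depends neither on $b$ nor on $T$. The bound \eqref{eq:entropy} would allow a vanishing fraction of the particles, for instance those staying near a slip surface, to produce entropy at a fixed rate. By (ii) this does not happen, whatever the geometry of the singular set.

\begin{corollary}\label{c:ruelle}
Let $b$ be divergence-free and $1$-periodic in time, with $b\in L^1((0,1);BV(\T^d))$. The time-one map $S$ of its flow has Lyapunov exponents $\lambda_1(x),\dots,\lambda_d(x)$ at almost every point, and its Kolmogorov--Sinai entropy satisfies
\begin{equation}\label{eq:ruelle}
h(S)\le\chi:=\int_{\T^d}\sum_i\lambda_i^+\dd x\le C\int_0^1|Eb_t|(\T^d)\dd t .
\end{equation}
Moreover, for every $s>0$,
\begin{equation}\label{eq:rate}
\limsup_{t\to\infty}\frac1t\log\frac1{\|P_t\|_s}\le\Big(1+\frac{2s}d\Big)\chi .
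\end{equation}
\end{corollary}

In particular, a periodic $BV$ flow without positive exponents, such as one that only cuts the fluid and rearranges the pieces rigidly, has zero entropy and cannot satisfy \eqref{eq:ELM}.

Our last result concerns $\kappa>0$. For Sobolev fields with $p>1$, logarithmic limits on the enhancement of diffusion were obtained in \cite{Se23}.

\begin{corollary}\label{c:diffusion}
Let $X$ be a Lagrangian process with $L=1$ and $0<\kappa\le1/4$, and let $p_T(x,\cdot)$ be the law of $X_T$ on $\T^d$ given $X_0=x$. Then
\[
\int_{\T^d}\sup_{U\subset\T^d}\big|p_T(x,U)-\Leb(U)\big|\dd x\ge1-\frac{C(\cost+T)}{\log(1/\kappa)} .
\]
\end{corollary}

Thus, for small $\kappa$, a divergence-free drift with $|Eb_t|(\T^d)\le1$ cannot bring the total variation mixing time below $c\log(1/\kappa)$, even if it depends on $\kappa$.

\subsection{Plan of the paper}
Section~\ref{s:tools} lists the known results we use. In Section~\ref{s:proofs} we first show how to encode a trajectory with respect to an arbitrary field of ellipsoids. We then prove Theorem~\ref{t:entropy} by choosing the ellipsoids, and finally deduce the other statements.

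\section{Tools}\label{s:tools}

\subsection{Entropy}
For random variables with finitely many values we have (see \cite{CT})
\begin{equation}\label{eq:triangle}
H(U|W)\le H(U|V)+H(V|W),\qquad H(U|V)-H(V|U)=H(U)-H(V).
\end{equation}
Fano's inequality states that $H(U|V)\le\log2+\Pb(U\ne V)\log N$ if $U$ and $V$ take values in a set of $N$ elements. We call \emph{predictor} any function $q(u|v)\ge0$ with $\sum_uq(u|v)\le1$ for all $v$. By Jensen's inequality, every predictor satisfies
\begin{equation}\label{eq:gibbs}
H(U|V)\le\E\big[-\log q(U|V)\big],
\end{equation}
with equality when $q$ is the conditional law of $U$ given $V$.

If $S:\T^d\to\T^d$ preserves $\Leb$ and $x$ is uniformly distributed, then (see \cite{Wa})
\begin{equation}\label{eq:KS}
m\,h(S)=h(S^m)\le\limsup_{n\to\infty}H\big([S^mx]_n\,\big|\,[x]_n\big)\qquad\text{for all }m\ge1 .
\end{equation}

\subsection{Bounded variation and bounded deformation}
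Fix a smooth radial kernel $\eta\ge0$, supported in $B_1$ and with unit mass, and let $\eta_\e=\e^{-d}\eta(\cdot/\e)$. Matrices are measured in the operator norm.

For $u\in BD(B_r)$, the Korn--Poincar\'e inequality \cite{Te} gives an infinitesimal rigid motion $R$ with $\|u-R\|_{L^1(B_r)}\le Cr|Eu|(B_r)$. Since $R*\eta_\e=R$, a covering by balls of radius $2\e$ with bounded overlap yields
\begin{equation}\label{eq:korn}
\|u-u*\eta_\e\|_{L^1(\T^d)}\le C\e\,|Eu|(\T^d)\qquad\text{for }u\in BD(\T^d),\ \e\le1 .
\end{equation}
If $u\in BV(B_1)$ and $0$ is a Lebesgue point of $u$, we have the potential estimate (see \cite{AFP})
\begin{equation}\label{eq:potential}
\fint_{B_1}|u(z)-u(0)|\dd z\le C\int_{B_1}|z|^{1-d}\dd|Du|(z).
\end{equation}

Let $D^su$ be the singular part of $Du$. We use Alberti's rank-one theorem in the following form.

\begin{theorem}[\cite{Al}]\label{t:alberti}
If $u\in BV(\T^d;\R^d)$ is divergence-free, then $D^su=\xi\otimes\zeta\,|D^su|$, where $\xi$ and $\zeta$ are orthogonal unit vectors $|D^su|$-almost everywhere.
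\end{theorem}

\subsection{Flows and their differentials}\label{ss:flows}
A divergence-free field $b\in L^1_tBV_x$ has a unique regular Lagrangian flow, which preserves $\Leb$ \cite{Am}. A map $S:\T^d\to\T^d$ is \emph{differentiable in measure}, with differential $W$, if for all $R,\delta>0$ the set
\begin{equation}\label{eq:bad}
\big\{(x,x')\ :\ |x'-x|\le R\e,\quad \operatorname{dist}_{\T^d}\big(S(x'),\,S(x)+W(x)(x'-x)\big)>\delta\e\big\}
\end{equation}
has measure $o(\e^d)$ as $\e\to0$.

\begin{theorem}[Bianchini--De Nitti \cite{BDN}]\label{t:BDN}
If $b\in L^1_tBV_x$ is divergence-free, its flow $X_T$ is differentiable in measure.\footnote{The result is stated on $\R^d$. To apply it on the torus, write $b$ on $\R^d$ as the divergence of an antisymmetric $W^{1,1}_{\rm loc}$ potential, and cut off the potential outside a large ball.}
\end{theorem}

Let $S_1,S_2$ preserve $\Leb$ and have differentials in measure $W_1,W_2$. Then $S_2\circ S_1$ has differential $(W_2\circ S_1)W_1$. To see this, discard the points $x$ where $|W_1|+|W_2\circ S_1|$ is large, and note that $S_1\times S_1$ preserves the measure of sets of pairs. In particular, if $S$ preserves $\Leb$ and has differential $W$, then $S^m$ has differential
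\[
W_m=(W\circ S^{m-1})\cdots(W\circ S)\,W .
\]
If $\log J(W)$ is integrable, the theorems of Oseledets and Kingman (see \cite{Wa}) provide the Lyapunov exponents $\lambda_i=\lim_m\frac1m\log\sigma_i(W_m)$ almost everywhere, and
\begin{equation}\label{eq:oseledets}
\lim_{m\to\infty}\frac1m\int_{\T^d}\log J(W_m)\dd x=\int_{\T^d}\sum_i\lambda_i^+\dd x .
\end{equation}

\section{Proofs of the results}\label{s:proofs}

\subsection{Encoding a trajectory}
We follow the particle with a trajectory of a regular field $v$, and correct that trajectory whenever the particle leaves a small ellipsoid around it. Tracking by finitely many corrections is familiar from control under data-rate constraints \cite{NEMM}. The difficulty here is that we cannot afford to record the times of the corrections. We therefore move each correction back to the last tick of a clock that is determined by the reference trajectory itself.

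Let $\e=1/n$. Given a smooth map $G:[0,T]\times\T^d\to SL_d(\R)$, we use the norms
\[
|z|_{t,y}:=\e^{-1}|G(t,y)z| .
\]
Position-dependent anisotropic distances were used for $BV$ flows by Nguyen \cite{Ng}. The letter $K$ denotes constants that depend on $d$ and $G$, but not on $n$.

\begin{proposition}\label{p:code}
Let $X$ be a Lagrangian process for $b$, and assume that $\kappa=0$ or $G\equiv\mathrm{Id}$. Let $v\in L^1((0,T);C^1(\T^d;\R^d))$ and $0\le\Lambda\in L^1((0,T);C^0(\T^d))$. Put $\dot G=\partial_tG+v\cdot\nabla G$ and $C_0=7^{d+1}$. Suppose that, whenever $|x-y|_{t,y}\le3$,
\begin{enumerate}
\item[(a)] $\frac12|z|_{t,y}\le|z|_{t,x}\le2|z|_{t,y}$ for all $z$;
\item[(b)] $C_0^{-1}\Lambda(t,y)\le\Lambda(t,x)\le C_0\Lambda(t,y)$;
\item[(c)] the symmetric part of $\big(\dot G(t,y)+G(t,y)\nabla v(t,x)\big)G(t,y)^{-1}$ has norm at most $\Lambda(t,y)$,
\end{enumerate}
where (b) and (c) are required for almost every $t$. Set $e(t,x):=|b(t,x)-v(t,x)|_{t,x}$. Then there is a predictor $q$ such that, almost surely,
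\begin{equation}\label{eq:code}
-\log q\big([X_T]_n\,\big|\,[X_0]_n\big)\le K+C\int_0^T(\Lambda+e)(t,X_t)\dd t+C\kappa Tn^2+M,
\end{equation}
where $\E M=0$, and $M=0$ if $\kappa=0$.
\end{proposition}

\begin{proof}
\textsc{Step 1: The alphabet.} A \emph{state} is a pair $(s,y)\in[0,T]\times\R^d$. It determines the trajectory $(y_t)_{t\ge s}$ of $v$ with $y_s=y$, which we call the reference trajectory. Fix a finite $\frac18$-net $F$ of $\overline B_2$. We allow $a:=\#F+1$ operations on states.
\begin{itemize}
\item \emph{Wait}: replace $(s,y)$ with $(s',y_{s'})$, where $s'$ is the largest time in $[s,T]$ such that $\int_s^{s'}\Lambda(t,y_t)\dd t\le\frac12$.
\item \emph{Shift by $z\in F$}: replace $(s,y)$ with $(s,\,y+\e G(s,y)^{-1}z)$.
\end{itemize}
Waiting does not change the reference trajectory. None of the operations depends on $X$.

The ellipsoid $\{x:|x-y_t|_{t,y_t}\le3\}$ is convex. Hence, by (c), two distinct trajectories $x_t,x'_t$ of $v$ satisfy
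\begin{equation}\label{eq:gronwall}
\Big|\frac{\mathrm d}{\mathrm dt}\log|x_t-x'_t|_{t,y_t}\Big|\le\Lambda(t,y_t)
\end{equation}
as long as they stay in it. On a time interval where $\int\Lambda(t,y_t)\dd t\le\frac12$, their distance changes at most by the factor $\exp(1/2)<2$, in either direction of time.

\smallskip
\textsc{Step 2: The word of a trajectory.} In each cube $Q$ fix a set $\Gamma_Q$ of at most $K$ points, so that every $x\in Q$ satisfies $|x-y|_{0,y}\le\frac12$ for some $y\in\Gamma_Q$. We start from a state $(0,y)$ chosen in this way for $x=X_0$. Here and below we always take the first admissible choice in a fixed order.

Suppose that at a time $\tau<T$ the current state $(s,y)$ satisfies
\begin{equation}\label{eq:invariant}
s\le\tau,\qquad\int_s^\tau\Lambda(t,y_t)\dd t\le\frac{C_0}2,\qquad|X_\tau-y_\tau|_{\tau,y_\tau}\le\frac12 .
\end{equation}
This holds for $\tau=0$. Let $\tau'$ be the first time after $\tau$ at which $|X_t-y_t|_{t,y_t}=1$, and let $\tau'=T$ if there is none. We wait repeatedly, as long as the time of the state is less than $T$ and the next wait does not take it beyond $\tau'$. Each wait, except possibly one that ends at $T$, uses up exactly $\frac12$ of the integral of $\Lambda(t,y_t)$. By \eqref{eq:invariant} and (b), the number of these waits is at most
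\begin{equation}\label{eq:waits}
1+C_0+2C_0\int_\tau^{\tau'}\Lambda(t,X_t)\dd t .
\end{equation}
If $\tau'=T$, we have reached a state $(T,y)$ with $|X_T-y|_{T,y}\le1$, and we stop.

If $\tau'<T$, the new state, still denoted by $(s,y)$, satisfies $\int_s^{\tau'}\Lambda(t,y_t)\dd t\le\frac12$. Let $\tilde y_t$ be the trajectory of $v$ with $\tilde y_{\tau'}=X_{\tau'}$. Using \eqref{eq:gronwall} backwards in time, we get $|\tilde y_t-y_t|_{t,y_t}\le2$ on $[s,\tau']$. Hence some shift leads to a state $(s,y')$ with $|y'-\tilde y_s|_{s,y}\le\frac18$, and we perform it. Using \eqref{eq:gronwall} forwards, we get
\[
|y'_t-\tilde y_t|_{t,y_t}\le\frac14\quad\text{and}\quad|y'_t-y_t|_{t,y_t}<3\qquad\text{for }t\in[s,\tau'].
\]
By (a) and (b), the state $(s,y')$ satisfies \eqref{eq:invariant} at time $\tau'$, and we repeat the procedure. The total number $N$ of shifts is finite, because $X$ is continuous and the trajectories of $v$ are equicontinuous.

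\smallskip
\textsc{Step 3: The length of the word.} Let now $y_t$ be the reference trajectory in use at time $t$, and put $D_t=\e^{-1}G(t,y_t)(X_t-y_t)$. The times $\tau'$ are stopping times, and each shift is determined by the path of $X$ up to $\tau'$. Thus $D$ is adapted, and $|D_t|\le1$. At each of the $N$ corrections, $|D_t|^2$ drops from $1$ to at most $\frac14$. Between corrections we write
\[
b(t,X_t)-v(t,y_t)=(b-v)(t,X_t)+\big(v(t,X_t)-v(t,y_t)\big),
\]
and we estimate the first term by (a) and the second by (c) and (b). If $\kappa>0$, then $G\equiv\mathrm{Id}$ and we use It\^o's formula. In both cases,
\[
\frac34N\le\frac14+\int_0^T(2C_0\Lambda+4e)(t,X_t)\dd t+2d\kappa Tn^2+2n\sqrt{2\kappa}\int_0^TD_t\cdot\mathrm dB_t .
\]
The last term has mean zero. Adding up \eqref{eq:waits}, we see that the length $|\omega|$ of the word $\omega$ of operations is bounded by an expression of the same form as the right-hand side of \eqref{eq:code}.

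\smallskip
\textsc{Step 4: The predictor.} Choose $K$ so that, in addition, every ellipsoid $\{x:|x-y|_{T,y}\le1\}$ meets at most $K$ cubes modulo $\Z^d$. Define
\[
q(Q'|Q):=K^{-2}\sum(2a)^{-|\omega|}.
\]
The sum runs over all pairs of a point of $\Gamma_Q$ and a nonempty word $\omega$ which lead to a state $(T,y)$ whose ellipsoid meets $Q'$. There are $a^j$ words of length $j$, so $\sum_{Q'}q(Q'|Q)\le1$. The word built in Step 2 contributes to $q([X_T]_n|[X_0]_n)$, and \eqref{eq:code} follows from Step 3.
\end{proof}

\subsection{Entropy at a fixed resolution}
We now choose $G$, $v$ and $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
\textsc{Step 1: Mollification.} Given $G$ and nonnegative measures $\mu_t$ on $\T^d$ with $\int_0^T\mu_t(\T^d)\dd t<\infty$, we set
\begin{align}
v(t,y)&:=\int_{B_1}b\big(t,y-\e G(t,y)^{-1}z\big)\,\eta(z)\dd z,\label{eq:v}\\
\Lambda(t,y)&:=C_1\e^{-d}\int_{\R^d}\big(1+|y-w|_{t,w}\big)^{-d-1}\dd\mu_t(w),\label{eq:Lambda}
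\end{align}
where $C_1$ is a large dimensional constant. These functions have the regularity required in Proposition~\ref{p:code}.

Suppose that $|x-y|_{t,y}\le3$. Then $|x-y|\le K\e$, so (a) holds for large $n$. Since $G$ is Lipschitz, for large $n$ and all $w$ we also have
\[
|x-y|_{t,w}\le3+K|y-w|\le3+\tfrac12|y-w|_{t,w}.
\]
Therefore $1+|x-w|_{t,w}$ and $1+|y-w|_{t,w}$ differ at most by a factor $7$, which gives (b). If $G\equiv\mathrm{Id}$, both (a) and (b) hold for every $n$.

\smallskip
\textsc{Step 2: Fields in $L^1_tBD_x$.} Take $G\equiv\mathrm{Id}$ and $\mu_t=|Eb_t|$. Then $v=b*\eta_\e$. For $|x-y|\le3\e$ we have
\[
|Ev(t,x)|\le C\e^{-d}\mu_t\big(B_{4\e}(y)\big)\le\Lambda(t,y),
\]
which is (c). By \eqref{eq:Lambda} and \eqref{eq:korn},
\[
\E\int_0^T(\Lambda+e)(t,X_t)\dd t\le L\int_0^T\!\!\int_{\T^d}(\Lambda+e)\dd x\dd t\le CL\int_0^T|Eb_t|(\T^d)\dd t .
\]
Here $K$ is a dimensional constant, so \eqref{eq:gibbs} and \eqref{eq:code} give the bound on $H_n(T)$. Moreover, $H([X_0]_n)=d\log n$ and $H([X_T]_n)\ge d\log n-\log L$. By \eqref{eq:triangle}, the second term in \eqref{eq:entropy} is at most $H_n(T)+\log L$. This proves (i).

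\smallskip
\textsc{Step 3: Fields in $L^1_tBV_x$, choice of the kernel.} From now on $b$ is as in (ii), and we write $S=X_T$ and $W=W_T$. We claim that for every $\delta>0$ there is a number $R$ such that, for all large $n$, some predictor $q$ satisfies
\begin{equation}\label{eq:UI}
\int_{\T^d}(\ell-R)^+\dd x\le C\delta,\qquad\text{where }\ell(x):=-\log q\big([S(x)]_n\,\big|\,[x]_n\big).
\end{equation}

Let $\sigma=|D^sb_t|\otimes\mathrm dt$, and write $D^sb_t\otimes\mathrm dt=A\sigma$. By Theorem~\ref{t:alberti}, $A=\xi\otimes\zeta$ with orthogonal unit vectors $\xi,\zeta$, at $\sigma$-almost every point. The matrix $Z=A^TA-AA^T=\zeta\otimes\zeta-\xi\otimes\xi$ is traceless, and
\[
\exp(\lambda Z)\,A\,\exp(-\lambda Z)=\exp(-2\lambda)\,A .
\]
We fix $\lambda$ large, and then approximate $Z$ in $L^1(\sigma)$ by a smooth traceless field $\tilde Z$ with $|\tilde Z|\le1$. In this way we obtain a smooth map $G=\exp(\lambda\tilde Z)$, with values in $SL_d(\R)$, such that
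\begin{equation}\label{eq:small}
\int|GAG^{-1}|\dd\sigma\le\delta .
\end{equation}
Choose $K_1$, depending only on $G$, such that $|\dot GG^{-1}|\le K_1(1+|v|)$. We use \eqref{eq:v} and \eqref{eq:Lambda} with
\[
\mu_t:=|G\,Db_t\,G^{-1}|+K_1(1+|b_t|)\,\Leb .
\]

We check (c), omitting $t$ from the notation. Differentiating \eqref{eq:v} gives
\[
\nabla v(x)=\e^{-d}\int\eta\Big(\frac{G(x)(x-w)}\e\Big)\dd Db(w)\,\big(\mathrm{Id}+O(K\e)\big).
\]
Let $|x-y|_y\le3$, and let $w$ be in the support of the integrand. Then $G(y)G(w)^{-1}=\mathrm{Id}+O(K\e)$, and $|y-w|_w\le8$ for large $n$. Bounding also $1+|v(y)|$ by means of \eqref{eq:v}, we get for large $n$
\[
|G(y)\nabla v(x)G(y)^{-1}|+|\dot G(y)G(y)^{-1}|\le C\e^{-d}\mu\big(\{w:|y-w|_w\le8\}\big)\le\Lambda(y).
\]
Next, we apply \eqref{eq:potential} to $z\mapsto\e^{-1}G(y)\,b(y-\e G(y)^{-1}z)$, and again replace $G(y)$ by $G(w)$. For almost every $y$ this gives
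\[
e(y)\le C\e^{-d}\int_{\{|y-w|_w\le2\}}|y-w|_w^{1-d}\dd\mu(w).
\]
Hence, with $k(r)=r^{1-d}(1+r)^{-2}$,
\begin{equation}\label{eq:conv}
(\Lambda+e)(t,y)\le C\e^{-d}\int_{\R^d}k\big(|y-w|_{t,w}\big)\dd\mu_t(w).
\end{equation}

The singular part of $\mu_t\otimes\mathrm dt$ has mass at most $\delta$, by \eqref{eq:small}. Truncating the density of the remaining part, we find a number $R_0$ and nonnegative measures $\nu_t$, independent of $n$, with
\[
\mu_t\le R_0\Leb+\nu_t,\qquad\int_0^T\nu_t(\T^d)\dd t\le2\delta .
\]
The measure $R_0\Leb$ contributes at most $KR_0$ to the right-hand side of \eqref{eq:conv}, at every point. The contribution of $\nu_t$ has integral at most $C\nu_t(\T^d)$ over $y\in\T^d$. This last constant does not depend on $G$, because $\det G=1$. Since the flow preserves $\Leb$, \eqref{eq:code} gives \eqref{eq:UI} with $R=K(1+R_0T)$.

\smallskip
\textsc{Step 4: The lower bound in \eqref{eq:limit}.} Choose a cube uniformly at random, and then two independent uniform points $x,x'$ in it. Call the pair \emph{good} if
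\[
\operatorname{dist}_{\T^d}\big(S(x'),\,S(x)+W(x)(x'-x)\big)\le\e .
\]
Let $\beta_n(x)$ be the probability, given $x$, that the pair is not good. By Theorem~\ref{t:BDN}, $\int\beta_n\to0$.

Let $p_n(x)$ be the probability, given $x$, that $[S(x')]_n=[S(x)]_n$. Then $H_n(T)=-\int\log p_n$. Fix $x$, and let $n$ be large in terms of $|W(x)|$. A good pair with $[S(x')]_n=[S(x)]_n$ satisfies $|x'-x|\le C\e$ and $|W(x)(x'-x)|\le C\e$. These conditions confine $x'$ to a set of volume at most $C\e^d/J(W(x))$. Therefore
\[
p_n(x)\le\frac C{J(W(x))}+\beta_n(x).
\]
Every subsequence has a further subsequence along which $\beta_n\to0$ almost everywhere. Since $-\log p_n\ge0$, Fatou's lemma gives
\[
\liminf_{n\to\infty}H_n(T)\ge\int_{\T^d}\log J(W)\dd x-C .
\]
In particular, $\log J(W)$ is integrable by (i).

\smallskip
\textsc{Step 5: The upper bound in \eqref{eq:limit}.} As in Ruelle's argument \cite{Ru}, the set
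\[
S(x)+\e\big(W(x)\overline B_{\sqrt d}+\overline B_1\big)
\]
meets at most $CJ(W(x))$ cubes. Let $u_x$ be the uniform probability on these cubes. With $q$ as in Step 3, consider the predictor
\[
\tilde q(Q'|Q):=\fint_Q\frac{q(Q'|Q)+u_x(Q')}2\dd x .
\]
By \eqref{eq:gibbs} and the convexity of $-\log$,
\[
H_n(T)\le\log2+\E\min\big\{\ell(x'),\,-\log u_x([S(x')]_n)\big\}.
\]
For good pairs the second entry of the minimum is at most $\log(CJ(W(x)))$. For the other pairs we use the first entry and \eqref{eq:UI}. We obtain
\[
H_n(T)\le C+\int_{\T^d}\log J(W)\dd x+R\int_{\T^d}\beta_n\dd x+C\delta .
\]
Taking $\delta=1$ and letting $n\to\infty$ completes the proof.
\end{proof}

\begin{remark}
Step 3 conjugates the full gradient by $G$, and the result is not controlled by $Eb$. This is the restriction met in \cite{IV}, and we do not claim \eqref{eq:limit} for $BD$ fields. The entropy is nevertheless finite in that class. Let $S$ be the time-one map of any measure-preserving flow of a field $b\in L^1((0,1);BD(\T^d))$. Repeating the flow periodically and using \eqref{eq:KS} and \eqref{eq:entropy}, we get $h(S)\le C\int_0^1|Eb_t|(\T^d)\dd t$.
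\end{remark}

\subsection{Bounds on mixing}
To use Sobolev norms we blur the grid. Let $U_0,U_T$ have law $\eta_\e\Leb$ and be independent of each other and of $X$. Put
\[
Y_0=[X_0+U_0]_n,\qquad Y_T=[X_T+U_T]_n,\qquad\varphi_Q=\one_Q*\eta_\e .
\]
Then $\Pb(Y_t=Q\,|\,X)=\varphi_Q(X_t)$ for $t=0,T$, and
\begin{equation}\label{eq:phi}
\int\varphi_Q=n^{-d},\qquad\|\varphi_Q\|_{H^s}\le C_sn^{s-d/2}.
\end{equation}
The cubes $Y_t$ and $[X_t]_n$ are equal or adjacent, so each has entropy at most $d\log3$ given the other. By \eqref{eq:triangle}, replacing one with the other changes a conditional entropy by at most $C$.

\begin{proof}[Proof of Theorem~\ref{t:mixing}]
\textsc{Step 1: Proof of (i).} Writing $\varphi_Q=n^{-d}+(\varphi_Q-n^{-d})$, and using $P_T1\le L$ and \eqref{eq:phi}, we get
\[
\Pb(Y_T=Q'\,|\,Y_0=Q)=n^d\int\varphi_{Q'}\,P_T\varphi_Q\le Ln^{-d}+C_sn^{2s}\|P_T\|_s .
\]
It follows that, for a suitable $c_s$ and every $n$,
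\begin{equation}\label{eq:spread}
\|P_T\|_s\le c_sn^{-d-2s}\qquad\Longrightarrow\qquad H_n(T)\ge d\log n-\log L-C .
\end{equation}
Take $n=\lceil\exp(C_2\cost)\rceil$, with $C_2$ a large dimensional constant. The inequality on the right of \eqref{eq:spread} then contradicts \eqref{eq:entropy}. Hence $\|P_T\|_s>c_sn^{-d-2s}$, which gives (i).

\smallskip
\textsc{Step 2: Proof of (ii).} Let $n=\lfloor m/2\rfloor$, and let $V$ be the index of the strip containing $X_0$. A cube meets at most four strips, so $H(V|[X_0]_n)\le\log4$. By \eqref{eq:triangle} and \eqref{eq:entropy},
\[
H\big(V\,\big|\,[X_T]_n\big)\le C\cost .
\]
Each cube $Q$ contains a ball of radius $1/m$, which fills a fixed proportion of it, and $\Pb(X_T\in Q)\le Ln^{-d}$. By assumption, we get $\Pb(V=k\,|\,X_T\in Q)\ge c\alpha/(Lm)$ for all $k$. So the conditional law of $V$ is a convex combination in which the uniform law has weight $c\alpha/L$. By concavity, its entropy is at least $c\alpha L^{-1}\log m$.

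\smallskip
\textsc{Step 3: Proof of (iii).} Let $\Sigma\subset[0,1]$ be the set in the statement, and let $\gamma$ be its measure. The set $\Sigma$ is closed, because $y\mapsto\one_{\{f<y\}}$ is continuous in $L^2$. Given an integer $N\ge4$, put $n=\lceil N^{4/\beta}\rceil$. For $k=1,\dots,N$, let $I_k$ be the interior of the convex hull of $\Sigma\cap[\frac{k-1}N,\frac kN]$. These intervals are disjoint, have length at most $1/N$ and have total length at least $\gamma$. The nonempty ones have their endpoints in $\Sigma$. Let $V=k$ if $f(X_0)\in I_k$, and let $V=0$ if $f(X_0)$ lies in none of them.

We first bound $H(V|Y_T)$ from above. Let $X_0'$ be uniform in $[X_0]_n$ and conditionally independent of $X_0$, and define $V'$ from $X_0'$ in the same way. By the assumption on $f$, we have $\E|f(X_0)-f(X_0')|\le CAN^{-4}$. If $V\ne V'$, then either $|f(X_0)-f(X_0')|>N^{-2}$, or $f(X_0)$ is within $N^{-2}$ of an endpoint of some $I_k$. Thus
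\[
\Pb(V\ne V')\le CAN^{-2}+4N^{-1}.
\]
By conditional independence and Fano's inequality, $H(V|[X_0]_n)\le H(V|V')\le C_A$. Then \eqref{eq:triangle} and \eqref{eq:entropy} give
\begin{equation}\label{eq:upperV}
H(V|Y_T)\le C_A\cost .
\end{equation}

For the lower bound, let $k\ge1$. By the definition of $\Sigma$, and by \eqref{eq:phi} with $s=1\le d/2$,
\[
\Pb(V=k,\ Y_T=Q)=\int\varphi_Q\,P_T\one_{\{f\in I_k\}}\le\frac{\Pb(Y_T=Q)}N+C_3\delta .
\]
Assume that $C_3\delta\le N^{-2}n^{-d}$. The cubes with $\Pb(Y_T=Q)<N^{-1}n^{-d}$ have total probability at most $1/N$. For all the other cubes, $\Pb(V=k\,|\,Y_T=Q)\le2/N$ for every $k\ge1$. Since $\Pb(V\ge1)\ge\gamma$, we obtain
\[
H(V|Y_T)\ge\Big(\gamma-\frac1N\Big)\log\frac N2 .
\]
With \eqref{eq:upperV}, this gives $\gamma\log N\le C_A\cost$. If $\delta$ is small in terms of $d$ and $\beta$, we can choose $N\ge\delta^{-c_\beta}$, and (iii) follows. For the remaining values of $\delta$ the statement is trivial, because $\cost\ge1$.
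\end{proof}

\begin{remark}
The exponential bound also holds for almost every Gaussian datum. Let $s>d/2$, and let $\theta=\sum_jg_j\theta_j$, where the $\theta_j$ form an orthonormal basis of the mean-zero functions in $H^s$ and the $g_j$ are independent standard Gaussians. Since $s>1$, there is $\varphi$ with $\|\varphi\|_{H^1}\le1$ such that the centred Gaussian variable $\int\varphi\,P_T\theta$ has standard deviation at least $\frac12\|P_T\|_s$. Hence $\|P_T\theta\|_{H^{-1}}\ge u\|P_T\|_s$ with probability at least $1-2u$. Now fix an incompressible flow with $\sup_{t>0}|Eb_t|(\T^d)\le1$, and take $u=t^{-2}$ at time $t$. By Theorem~\ref{t:mixing}(i) and the Borel--Cantelli lemma, almost surely $\|P_t\theta\|_{H^{-1}}\ge\exp(-C_st)$ for all large integers $t$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{c:ruelle}]
By uniqueness of the flow, $X_m=S^m$. By Theorem~\ref{t:entropy}(ii), $\log J(W_1)$ is integrable, so the exponents exist and \eqref{eq:oseledets} holds. The constant in \eqref{eq:limit} does not depend on $T$. Therefore
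\begin{equation}\label{eq:chi}
\lim_{m\to\infty}\frac1m\limsup_{n\to\infty}H_n(m)=\chi .
\end{equation}
The two inequalities in \eqref{eq:ruelle} now follow from \eqref{eq:KS} and \eqref{eq:entropy}, respectively.

Fix $\delta>0$. By \eqref{eq:chi}, there are $m$ and $n_0$ such that $H_n(m)\le(\chi+\delta)m$ for all $n\ge n_0$. We split $[0,t]$ into intervals of length $m$ and a shorter remainder, to which we apply \eqref{eq:entropy}. Since the flow is periodic and preserves $\Leb$, \eqref{eq:triangle} gives
\[
H_n(t)\le(\chi+\delta)t+C_{b,m}\qquad\text{for all }t>0,\ n\ge n_0 .
\]
Take $n=\lceil\exp((\chi+2\delta)t/d)\rceil$. For large $t$ the inequality on the right of \eqref{eq:spread} fails, so $\|P_t\|_s>c_sn^{-d-2s}$. Letting $t\to\infty$ and then $\delta\to0$, we obtain \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:diffusion}]
Take $n=\lfloor\kappa^{-1/2}\rfloor$, so that $H_n(T)\le C(\cost+T)$ by \eqref{eq:entropy}. Let $q$ be the conditional law of $[X_T]_n$ given $[X_0]_n$. For $x\in\T^d$, let $U(x)$ be the union of the cubes $Q'$ with $q(Q'|[x]_n)\ge n^{-d/2}$. There are at most $n^{d/2}$ such cubes, so $\Leb(U(x))\le n^{-d/2}$. By Markov's inequality for $-\log q$,
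\[
\Pb\big(X_T\notin U(X_0)\big)\le\frac{2H_n(T)}{d\log n}.
\]
Hence
\[
\int_{\T^d}\big(p_T(x,U(x))-\Leb(U(x))\big)\dd x\ge1-\frac{2H_n(T)}{d\log n}-n^{-d/2}\ge1-\frac{C(\cost+T)}{\log(1/\kappa)} .\qedhere
\]
\end{proof}

\end{document}
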